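\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\posmod}{\overset{+}{\rightarrow}}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Holonomy of the normal bundle of a canonical curve]{The normal bundle of a general canonical curve of genus at least \(9\) has full holonomy}
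\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the normal bundle of a general complex canonical curve of genus \(g=7\) or \(g\geq 9\) has projective holonomy group \(\PGL_{g-2}\). Equivalently, all of its Schur functors are stable. This fails in genus \(8\). In positive characteristic, we prove that the normal bundle of the generic canonical curve of genus at least \(7\) is strongly semistable.
\end{abstract}
\maketitle

\section{Introduction}

Let \(C\subset\pp^{g-1}\) be a smooth complex canonical curve of genus \(g\). Its normal bundle \(N_C\) has rank \(g-2\), and \(\det N_C(-1)\simeq\omega_C^{3}\). Many other bundles on \(C\) arise from \(N_C\) by applying a Schur functor \(S_\lambda\). Examples are the graded pieces \(I_C^m/I_C^{m+1}\simeq\Sym^mN_C^*\) of the formal neighborhood of \(C\), and the sheaves \(\mathcal{T}or_m(\O_C,\O_C)\simeq\wedge^mN_C^*\).

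By the theorem of Narasimhan and Seshadri \cite{NS}, a stable bundle \(V\) of rank \(r\) on \(C\) determines a representation \(\pi_1(C)\to\operatorname{PU}(r)\). The Zariski closure of its image is the (projective) \defi{holonomy group} \(\Hol(V)\subseteq\PGL_r\); see \cite{BK}. This group determines how every tensor power of \(V\) decomposes. We say that \(V\) has \defi{full holonomy} if it is stable and \(\Hol(V)=\PGL_r\). This holds exactly when every nonzero \(S_\lambda V\) is stable.

Aprodu, Farkas and Ortega \cite{AFO} conjectured that \(N_C\) is stable for a general curve of genus \(g\geq7\), and proved this in genus \(7\). Bruns \cite{Bruns} treated genus \(8\). Coskun, Larson and Vogt \cite{CLV} proved semistability for all \(g\geq7\), which gives stability when \(g-2\) is prime to \(6\). For other embeddings, see \cite{CLV22, CS, CJL, Liu, DS} and the survey \cite{survey}. Stability says only that the Narasimhan--Seshadri representation exists and is irreducible. We determine the closure of its image.

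\begin{thm}\label{thm:main}
Let \(C\) be a general complex canonical curve of genus \(g=7\) or \(g\geq9\). Then \(N_C\) has full holonomy.
\end{thm}

\noindent
The conclusion holds on a Zariski open subset of \(M_g\), so one open set works for all \(\lambda\). The case \(\lambda=(1)\), together with \cite{Bruns}, is the conjecture of Aprodu, Farkas and Ortega over \(\cc\). We can also include the restricted tangent bundle.

\begin{cor}\label{cor:all}
For \(C\) as in Theorem \ref{thm:main}, every nonzero bundle of the form
\[S_\lambda N_C\otimes S_\mu\big(T_{\pp^{g-1}}|_C\big)\]
is stable. In particular, \(I_C^m/I_C^{m+1}\) is stable for all \(m\geq1\).
\end{cor}

\begin{rem}
Genus \(8\) is a true exception. A general curve of genus \(8\) is a linear section of \(G(2,6)\) \cite{Mukai}. Its normal bundle is therefore a twist of \(\wedge^2Q|_C\), where \(Q\) is the tautological quotient of rank \(4\). The wedge product confines the holonomy to \(\operatorname{PSO}_6\), and \(\Sym^2N_C\) has a line bundle as a summand. For \(4\leq g\leq6\), the bundle \(N_C\) is not stable \cite[Remark 1]{CLV}.
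\end{rem}

Our proof of Theorem \ref{thm:main} needs characteristic zero, and in characteristic \(p\) we prove less. Recall that a bundle is \defi{strongly (semi)stable} if all its Frobenius pullbacks are (semi)stable.

\begin{thm}\label{thm:charp}
In characteristic \(p>0\), the normal bundle of the geometric generic canonical curve of genus \(g\geq7\) is strongly semistable. It is strongly stable if \(g-2\) is prime to \(3p\).
\end{thm}

\noindent
For odd \(g\), strong semistability also follows from the degeneration in \cite{CLV}. For even \(g\), the limit bundle used there is unstable on one component.

To prove Theorem \ref{thm:main}, we degenerate \(C\) to the union of an elliptic curve \(E\) and a genus \(2\) curve \(Y\) meeting in \(g-2\) points. In \S\ref{sec:degen} and \S\ref{sec:restrictions}, we show that the normal bundle splits on \(E\) into multiplicatively independent line bundles, which monodromy permutes transitively. These play the role of a maximal torus. On \(Y\) we only bound the slopes. In \S\ref{sec:natural}, we show that this suffices to control subbundles of \(\End N_C\) of small rank. In \S\ref{sec:complete}, the Strong Franchetta Theorem and a property of the mapping class group reduce the problem to such subbundles. We prove Theorem \ref{thm:charp} in \S\ref{sec:charp}. From \cite{CLV} we take the use of pointing bundles and of the Franchetta theorem, and the method of testing a natural subbundle by how its determinant varies.

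\section{Preliminaries}

The characteristic is zero except in \S\ref{sec:degen} and \S\ref{sec:charp}. The \defi{slopes} of a bundle are the slopes of its Harder--Narasimhan (HN) factors. We use two standard facts freely. If \(V\) specializes to an iterated extension of bundles with slopes in \([a,b]\), then the slopes of \(V\) lie in \([a,b]\). If \(H^0(V\otimes M)=H^1(V\otimes M)=0\) for a line bundle \(M\), then \(V\) is semistable.

\subsection{Holonomy}
Let \(V\) be stable of rank \(r\geq2\). The group \(\Hol(V)\subseteq\PGL(V_x)\) is reductive and acts irreducibly on the fiber \(V_x\). Each bundle \(V^{\otimes a}\otimes V^{*\otimes b}\) is polystable, and its direct summands correspond to the invariant subspaces of its fiber \cite[\S1]{BK}. Moreover, \(\Hol(V)\) is the Tannaka group of \(\End V\) in the category of polystable bundles of degree zero. It is therefore defined algebraically, and is compatible with isomorphisms of the ground field.

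\begin{lem}\label{lem:open}
Full holonomy is a Zariski open condition in families.
\end{lem}
\begin{proof}
By Jordan's theorem, there is an integer \(m\) bounding the dimensions of the irreducible representations of all finite subgroups of \(\SL_r\). If \(V\) and its bundle of traceless endomorphisms are stable, then the Lie algebra of \(\Hol(V)\) is \(0\) or \(\fsl_r\). If \(\Sym^mV\) is also stable, then \(\Hol(V)\) is infinite. Thus full holonomy is equivalent to the stability of these three bundles.
\end{proof}

\subsection{Natural objects on the generic curve}
Let \(g\geq3\) and \(K=\cc(M_g)\), and let \(C\) be the generic curve over \(\bar K\). Since \(\bar K\) is abstractly isomorphic to \(\cc\), the above discussion applies to \(C\). A subbundle of a bundle defined over \(K\) is \defi{natural} if it is invariant under \(\Gal(\bar K/K)\). A line bundle on \(C\), or a cover of \(C\), is \defi{natural} if its isomorphism class is invariant.

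\begin{thm}[Strong Franchetta Theorem \cite{Mestrano}]\label{thm:franchetta}
Every natural line bundle on \(C\) is a power of \(\omega_C\).
\end{thm}

\begin{lem}\label{lem:covers}
A natural \'etale cover of \(C\) of degree at most \(g\) is a disjoint union of copies of \(C\).
\end{lem}
\begin{proof}
Let \(\pi=\langle a_i,b_i\mid\prod[a_i,b_i]\rangle\) be the surface group. The group \(\Gal(\bar K/K)\) surjects onto the \'etale fundamental group of the moduli stack. So the cover is given by a \(\pi\)-set whose isomorphism class is fixed by the mapping class group. Hence the pointed mapping class group \(\operatorname{Aut}^+(\pi)\) permutes the point stabilizers, of which there are at most \(g\).

By Berrick, Gebhardt and Paris \cite{BGP}, the mapping class group of a surface of genus \(g\geq 3\) with one boundary component has no proper subgroup of index less than \(2^{g-1}(2^g-1)\). The same is then true of its quotient \(\operatorname{Aut}^+(\pi)\). Thus \(\operatorname{Aut}^+(\pi)\) preserves each stabilizer \(\Pi\), which is therefore normal, and acts trivially on \(\pi/\Pi\). The Dehn twists \(a_i\mapsto a_ib_i\) and \(b_i\mapsto b_ia_i\) now show that \(\Pi=\pi\).
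\end{proof}

The next lemma adapts the isomonodromy argument of Biswas, Heu and Hurtubise \cite{BHH} and of Landesman and Litt \cite{LL}.

\begin{lem}\label{lem:infinite}
Let \(V\) be a stable bundle of rank at least \(2\) on the generic curve \(C\), and let \(L\subset V\) be a line subbundle. If \((V/L)^*\otimes L\otimes\omega_C\) is generically generated by global sections, then \(\Hol(V)\) is infinite.
\end{lem}
\begin{proof}
Suppose \(\Hol(V)\) is finite. Then \(\pp V\) is the flat bundle associated to a finite \'etale Galois cover of \(C\). Spread out all the data to a family \(\mathcal C\to S\), with \(S\) \'etale over the moduli stack. The cover gives \(\pp V\) a flat connection over the total space \(\mathcal C\). Put \(Q=L^{-1}\otimes V/L\). The covariant derivative of the section \(\pp L\) is a map \(T_{\mathcal C}|_C\to Q\). Let \(s\colon T_C\to Q\) be its restriction.

Since \(s\) extends to \(T_{\mathcal C}|_C\), the map \(H^1(T_C)\to H^1(Q)\) kills all Kodaira--Spencer classes, and hence is zero. By Serre duality, \(H^0(Q^*\otimes\omega_C)\to H^0(\omega_C^2)\) is zero. Our hypothesis then forces \(s=0\). So \(\pp L\) is horizontal, contradicting the irreducibility of \(\Hol(V)\).
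\end{proof}

\subsection{Limits of subbundles}
Let \(\mathcal C\) be a family of nodal curves over a discrete valuation ring, with smooth generic fiber and relative dualizing sheaf \(\omega\). Suppose the special fiber consists of two smooth curves \(E\) and \(Y\) meeting in \(n\) points. Let \(\mathcal V\) be a vector bundle on \(\mathcal C\), and let \(F\) be a subbundle of \(\mathcal V\) on the geometric generic fiber. After a finite base change, \(F\) has a limit at the generic point of \(E\). This limit extends to a subbundle \(F_E\subseteq\mathcal V|_E\). Define \(F_Y\) in the same way.

\begin{lem}\label{lem:limit}
Suppose \(\det F\simeq\omega^\alpha\). If \(\deg F_Y<\alpha\deg\omega|_Y+n\), then \(\deg F_E\geq\alpha\deg\omega|_E\).
\end{lem}
\begin{proof}
Make the base change and pass to the minimal resolution. Now \(E\) and \(Y\) are joined by \(n\) chains of rational curves, possibly empty, on which \(\mathcal V\) and \(\omega\) are trivial. The saturated extension \(\mathcal F\subseteq\mathcal V\) of \(F\) is reflexive on a regular surface, so it is locally free. The map \(\mathcal F|_Z\to\mathcal V|_Z\) is injective for each component \(Z\) of the special fiber.

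Write \(\det\mathcal F\simeq\omega^\alpha(\sum\varphi(Z)Z)\), with \(\varphi(Z)\in\mathbb Z\). Then
\[\deg\mathcal F|_Z=\alpha\deg\omega|_Z+\sum\big(\varphi(Z')-\varphi(Z)\big),\]
where the sum is over the nodes on \(Z\), and \(Z'\) is the other component through the node. On the rational components this degree is at most \(0\). So \(\varphi\) is concave along each of the \(n\) paths from \(Y\) to \(E\). If \(\varphi(E)>\varphi(Y)\), the first step away from \(Y\) on each path increases \(\varphi\) by at least \(1\), contradicting the hypothesis. Hence \(\varphi(E)\leq\varphi(Y)\). By concavity, no first step away from \(E\) decreases \(\varphi\), and so \(\deg F_E\geq\deg\mathcal F|_E\geq\alpha\deg\omega|_E\).
\end{proof}

\section{The degeneration}\label{sec:degen}

Let \(Z\) and \(Z'\) be smooth curves, each of genus \(1\) or \(2\), and let \(\gamma\) be the genus of \(Z'\). Glue \(n\geq3\) general points \(p_i\in Z\) to general points \(p_i'\in Z'\), and put \(\Gamma=p_1+\dots+p_n\). The canonical series of \(Z\cup Z'\) embeds \(Z\) by the complete series of \(L=\omega_Z(\Gamma)\), and similarly for \(Z'\). The span of each component meets the other component in the reduced scheme of nodes. So \(Z\cup Z'\) is canonically embedded.

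\subsection{Model bundles}
Write \(N_\Gamma\) for the normal bundle of \(Z\) in its span, twisted by \(L^{-1}\). Its dual is the kernel of the map from \(H^0(L)\otimes\O_Z\) onto the bundle of first jets of \(L\). It has rank \(n-2\) and degree \(2n\) if \(Z\) has genus \(1\), and rank \(n-1\) and degree \(2n+6\) if \(Z\) has genus \(2\). Every linear functional on \(H^0(L)\) gives a section of \(N_\Gamma\). We write \(e_i\) for the residue at \(p_i\), and also for the resulting section.

For a section \(t\) of a bundle \(V\) with \(t(p)\neq0\), the \defi{positive modification} \(V[p\posmod t]\) is the sheaf of sections having at most a simple pole at \(p\), in the direction \(t(p)\).

\begin{defin}
Let \(q_1,\dots,q_n\) be general scalars, and let \(h_0,\dots,h_{\gamma-1}\) be the standard basis of \(\O_Z^{\gamma}\). The \defi{model bundle} is
\[(N_\Gamma\oplus\O_Z^{\gamma})[p_1\posmod t_1]\cdots[p_n\posmod t_n],\qquad\text{where}\quad t_i=\sum_{s<\gamma}q_i^sh_s+\sum_{j\neq i}\frac{e_j}{q_i-q_j}.\]
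We need the following three cases.
\[\begin{array}{c|cccc}
&\text{genus of \(Z\)}&\gamma&\text{rank}&\text{degree}\\\hline
A_n&1&2&n&3n\\
B_n&2&1&n&3n+6\\
D_n&1&1&n-1&3n
\end{array}\]
\end{defin}

\begin{lem}\label{lem:model}
By moving only the points \(p_i'\), one can specialize \(N_{Z\cup Z'}(-1)|_Z\) to the model bundle.
\end{lem}
\begin{proof}
Choose a local coordinate \(w\) at a general point of \(Z'\), and a basis of regular forms \(\eta_s=(w^s+O(w^\gamma))\,dw\) for \(s<\gamma\). Put \(w(p_j')=\epsilon q_j\). There are forms \(\beta_j\), with poles only at \(p_j'\) and at one fixed auxiliary point, both simple, such that \(\beta_j-dw/(w-\epsilon q_j)\) is regular at \(w=\epsilon=0\). Every section of \(\omega_{Z\cup Z'}\) can be written uniquely as \((\alpha,-\beta)\), where \(\alpha\in H^0(L)\) and
\[\beta=\sum_{s<\gamma}\epsilon^{-s-1}h_s\eta_s+\sum_je_j(\alpha)\beta_j.\]
The coordinates \(h_s\) identify the twisted normal bundle of \(Z\) in the canonical space with \(N_\Gamma\oplus\O_Z^\gamma\). By \cite[Corollary 3.2]{HH}, the bundle \(N_{Z\cup Z'}(-1)|_Z\) is its positive modification at each \(p_i\) towards the tangent line of \(Z'\). That line is spanned by \(e_i\) and the functional \(t_i'\) giving the constant term of the Laurent expansion of \(\beta\) at \(p_i'\). Finally, \(\epsilon t_i'\) tends to \(t_i\) as \(\epsilon\to0\).
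\end{proof}

\subsection{Collisions}
Let \(I\subset\{1,\dots,n\}\) have two or three elements, with \(n-|I|\geq3\). Put \(\Gamma'=\sum_{j\notin I}p_j\). Projection from the points indexed by \(I\) gives the pointing bundle sequence
\begin{equation}\label{eq:pointing}
0\to\bigoplus_{i\in I}\O(2p_i)\to N_\Gamma\to N_{\Gamma'}\to0;
\end{equation}
see \cite[\S2.2]{CLV}. For \(i\in I\), the section \(e_i\) is the canonical section of \(\O(2p_i)\). For \(j\notin I\), the section \(e_j\) maps to the section of the same name in \(N_{\Gamma'}\).

Choose distinct scalars \(u_i\) for \(i\in I\), and put \(c_{ij}=1/(u_i-u_j)\). Let \(P_I\) be the positive modification of \(\bigoplus_{i\in I}\O(2p_i)\) at each \(p_i\), \(i\in I\), towards \(\sum_{j\in I\smallsetminus i}c_{ij}e_j\). For \(y\notin I\), put \(P_{I,y}=P_I[p_y\posmod\sum_{j\in I}e_j]\).

\begin{lem}\label{lem:collide}
Let \(V\) and \(V'\) be the model bundles for \(\Gamma\) and \(\Gamma'\). By moving only the \(q_i\), one can specialize \(V\) to an extension with either
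\begin{enumerate}
\item subbundle \(P_I\) and quotient \(V'\), or
\item subbundle \(P_{I,y}\) and quotient \(V'\) with its modification at \(p_y\) omitted.
\end{enumerate}
The same holds if some modifications, at indices outside \(I\cup\{y\}\), have already been omitted.
\end{lem}
\begin{proof}
Put \(q_i=q+\epsilon u_i\) for \(i\in I\), and let \(\epsilon\to0\). For \(i\in I\), the section \(\epsilon t_i\) tends to the direction defining \(P_I\), which lies in the subbundle of \eqref{eq:pointing}. For \(j\notin I\), the limit of \(t_j\) projects to the direction defining \(V'\), which is nonzero. This proves (1). For (2), we also let \(q_y\to q\), so that \((q_y-q)t_y\) tends to \(\sum_{j\in I}e_j\).
\end{proof}

\begin{lem}\label{lem:clusters}
The bundle \(P_I\) is semistable of slope \(3\), and
\[P_{\{i,j\}}\simeq\O(2p_i+p_j)\oplus\O(p_i+2p_j).\]
If \(Z\) has genus \(2\) and the characteristic is zero, then \(P_{I,y}\) is stable of slope \(3+1/|I|\).
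\end{lem}
\begin{proof}
For \(|I|=2\), the formula is immediate. The two summands are the only line subbundles of degree \(3\), and neither contains \(e_i+e_j\) at \(p_y\). Hence \(P_{I,y}\) is stable.

Let \(I=\{1,2,3\}\) and \(\sigma=p_1+p_2+p_3\). We have inclusions
\[P_I\subset\bigoplus_j\O(\sigma+p_j)\qquad\text{and}\qquad P_I^*\subset\bigoplus_j\O(-2p_j).\]
Each is defined by one linear condition at each \(p_i\). The condition involves the two components with \(j\neq i\), both with nonzero coefficient. A line subbundle of \(P_I\) of degree at least \(4\), or of \(P_I^*\) of degree at least \(-2\), would be one of the pairwise nonisomorphic summands on the right. These violate the conditions, so \(P_I\) is semistable.

In genus \(2\), it suffices to show that \(P_I\) is stable, since then every proper subbundle of \(P_{I,y}\) has slope at most \(3\). Let \(A\) be a line bundle of degree \(3\), and let \((f_1,f_2,f_3)\) be a nonzero map \(A\to P_I\) or \(A^{-1}\to P_I^*\). Each \(f_j\) is a section of a line bundle of degree \(1\).

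Suppose some component vanishes, say \(f_3=0\). The conditions at \(p_1\) and \(p_2\) give \(f_2(p_1)=f_1(p_2)=0\). The condition at \(p_3\) then shows that \(f_1\) and \(f_2\) are both nonzero. Comparing their divisors gives \(2p_1\sim2p_2\) in the first case and \(p_1\sim p_2\) in the second. Both are false, so each \(f_j\) is nonzero. Let \(x_j\) be its zero.

On a curve of genus \(2\), a nonzero divisor class is a difference of two points in at most two ways. For a map \(A\to P_I\), the three classes \(p_j-x_j\) agree, so \(x_j=p_j\). Then \(A=\O(\sigma)\), and each \(f_j\) is a constant times the natural inclusion. The three conditions give \(c_{12}c_{23}c_{31}=c_{21}c_{32}c_{13}\), contradicting \(c_{ij}=-c_{ji}\). For a map \(A^{-1}\to P_I^*\), we have \(A\simeq\O(2p_j+x_j)\) for all \(j\). The cases \(j=1,2\) leave finitely many choices of \(A\), and each allows only finitely many \(p_3\). This contradicts the generality of \(p_3\).
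\end{proof}

\section{The restrictions to \(E\) and \(Y\)}\label{sec:restrictions}

Fix a complex elliptic curve \(E\) and a general complex curve \(Y\) of genus \(2\). We study \(A_n\) on \(E\) and \(B_n\) on \(Y\), using three known results on normal bundles.
\begin{itemize}
\item The normal bundle of an elliptic normal curve is semistable \cite[Theorem 4.1]{EL}.
\item The normal bundle \(N\) of a general curve of genus \(2\) and degree \(8\) in \(\pp^6\) satisfies interpolation \cite[Theorem 1.3]{ALY}. In particular, \(H^0(N(-D))=0\) for a general divisor \(D\) of degree \(11\).
\item The normal bundle of a general curve of genus \(2\) and degree \(9\) in \(\pp^7\) is semistable \cite[Theorem 2.1]{Liu}. We use this only for \(g=17\) and \(g=23\).
\end{itemize}

\begin{lem}\label{lem:base}
The bundles \(A_6\), \(A_7\) and \(B_6\) are semistable.
\end{lem}
\begin{proof}
The bundle \(A_6\) contains \(N_\Gamma\), which is semistable of slope \(3\). The quotient is the modification of \(\O^2\) at each \(p_i\) towards \((1,q_i)\). It specializes to \(\O(p_1+p_2+p_3)\oplus\O(p_4+p_5+p_6)\). Hence \(A_6\) is semistable.

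For each of the other two bundles \(V\), we find a line bundle \(M\) with \(\chi(V^*\otimes M)=h^0(V^*\otimes M)=0\). A section of \(V^*\otimes M\) consists of
\[\rho\in H^0(N_\Gamma^*\otimes M)=H^0\big(Z\times Z,(M\boxtimes L)(-2\Delta)\big)\qquad\text{and}\qquad\phi_s\in H^0(M),\]
subject to the equations
\begin{equation}\label{eq:system}
\sum_{s<\gamma}q_i^s\phi_s(p_i)+\sum_{j\neq i}\frac{\rho(p_i,p_j)}{q_i-q_j}=0\qquad(1\leq i\leq n).
\end{equation}
Here \(L|_{p_j}\) is trivialized by the residue. To show that this system has no nonzero solution, we may rescale its rows and columns and then specialize.

\smallskip\noindent\emph{The bundle \(A_7\).}
Take \(M=\O(p_1+p_3+p_4)\). The bundle \(N_\Gamma^*\otimes M\) is semistable of degree \(1\), so its sections are the multiples of a single section \(\rho_0\). This section depends only on \(L\) and \(M\). Since \((L,M,p_1,p_2)\) is general, \(\rho_0(p_1,p_2)\neq0\). Put \(q_1=\epsilon\), \(q_2=0\) and \(\rho=\epsilon c\rho_0\), and let \(\epsilon\to0\). Then let \(q_3,q_4\to0\) and \(q_5,q_6,q_7\to\infty\). The system becomes
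\begin{gather*}
\phi_0(p_1)+c\rho_0(p_1,p_2)=0,\qquad\phi_0(p_2)-c\rho_0(p_2,p_1)=0,\\
\phi_0(p_3)=\phi_0(p_4)=0,\qquad\phi_1(p_5)=\phi_1(p_6)=\phi_1(p_7)=0.
\end{gather*}
The second line gives \(\phi_1=0\) and, by the choice of \(M\), also \(\phi_0(p_1)=0\). Hence \(c=0\). Then \(\phi_0\) vanishes at four points, so \(\phi_0=0\).

\smallskip\noindent\emph{The bundle \(B_6\).}
Take \(M\) general of degree \(5\). By interpolation, Riemann--Roch and Serre duality, \(h^0(N_\Gamma^*\otimes M)=2\). The series \(|M|\) embeds \(Y\) in \(\pp^3\), where it lies on a quadric. Its bilinear form is a nonzero section \(Q\) of \((M\boxtimes M)(-2\Delta)\). Since \(h^0(L\otimes M^{-1})=2\), every \(\rho\) has the form \(Q(x,y)f(y)\) with \(f\in H^0(L\otimes M^{-1})\). As \(q_1\to q_2\), the first two equations of \eqref{eq:system} become \(\rho(p_1,p_2)=\rho(p_2,p_1)=0\). Since \((L,M,p_1,p_2)\) is general, they force \(f=0\). The remaining equations say that \(\phi_0\) vanishes at four general points, so \(\phi_0=0\).
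\end{proof}

Put \(\delta_{15}=\frac12\) and \(\delta_{21}=\frac13\), and put \(\delta_n=1\) for all other \(n\).

\begin{prop}\label{prop:slopes}
For \(n\geq6\), the bundle \(A_n\) is semistable of slope \(3\). For \(n\geq8\), the slopes of \(B_n\) lie in \([3,3+\delta_n]\).
\end{prop}
\begin{proof}
By Lemmas \ref{lem:collide}(1) and \ref{lem:clusters}, we may repeatedly remove two or three points, each time splitting off a semistable subbundle of slope \(3\). This reduces \(A_n\) to \(A_6\) or \(A_7\). It reduces \(B_n\) to \(B_6\), which is semistable of slope \(4\).

For \(B_{15}\), we instead apply Lemma \ref{lem:collide}(2) to four pairs. For \(B_{21}\), we apply it to four triples, and apply Lemma \ref{lem:collide}(1) to one pair. The subbundles split off have slope \(\frac72\) in the first case, and slope \(\frac{10}3\) or \(3\) in the second. In both cases a divisor \(\Gamma'\) of seven points remains, and three of them, say \(p_1,p_2,p_3\), still carry a modification. The last quotient is thus an extension of \(\O(p_1+p_2+p_3)\) by \(N_{\Gamma'}\). By \cite{Liu}, the bundle \(N_{\Gamma'}\) is semistable of slope \(\frac{10}3\).
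\end{proof}

Let \(k=\cc(E^n\times Y^n)\). Let \(E\cup Y\) be the curve of genus \(n+2\) over \(k\) obtained by gluing at the generic points \(p_i\in E\) and \(p_i'\in Y\).

\begin{prop}\label{prop:torus}
Let \(n\geq8\). Over \(\bar k\), we have
\[N_{E\cup Y}(-1)|_E\simeq L_1\oplus\dots\oplus L_n,\]
where the \(L_i\) are line bundles of degree \(3\). They are permuted transitively by \(\Gal(\bar k/k)\). Moreover, \(\bigotimes L_i^{m_i}\) is trivial only if all \(m_i\) are zero.
\end{prop}
\begin{proof}
The bundle is semistable of slope \(3\), by Lemma \ref{lem:model} and Proposition \ref{prop:slopes}. So its Jordan--H\"older factors are line bundles \(L_1,\dots,L_n\) of degree \(3\). For any \(i\neq j\), we can specialize it, keeping \(\Gamma\) generic, to an extension of \(A_{n-2}\) by \(P_{\{i,j\}}\). This limit is semistable. Hence the factors specialize to
\begin{equation}\label{eq:factors}
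\O(2p_i+p_j),\qquad\O(p_i+2p_j),\qquad\text{and \(n-2\) line bundles independent of \(p_i\) and \(p_j\).}
\end{equation}

Take a Galois-invariant submultiset of the factors, with \(r\) elements. Their tensor product defines a rational map \(E^n\times Y^n\dashrightarrow\Pic^{3r}E\simeq E\). Such a map has the form \(\sum a_i(p_i)+\psi(p_1',\dots,p_n')\), where the \(a_i\) are endomorphisms of \(E\). Translating all the \(p_i\) at once translates the bundle, so \(\sum a_i=3r\). By \eqref{eq:factors},
\[(a_i,a_j)\in\{(0,0),(2,1),(1,2),(3,3)\}\qquad\text{for all }i\neq j.\]
Comparing three indices shows that the \(a_i\) are all \(0\) or all \(3\). Thus \(r=0\) or \(r=n\). It follows that the \(L_i\) are distinct and form one orbit. Since they are distinct, the bundle is their direct sum.

Now suppose \(\bigotimes L_i^{m_i}\) is trivial. Number the factors so that \(L_1\) and \(L_2\) specialize to the first two bundles in \eqref{eq:factors}. Then \(2m_1+m_2=m_1+2m_2=0\), so \(m_1=0\). This holds for every relation. The set of relations is Galois-invariant, so transitivity shows that all \(m_i\) vanish.
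\end{proof}

\section{Natural subbundles}\label{sec:natural}

Let \(C\) be the generic curve of genus \(g\). Put \(n=g-2\) and \(\N=N_C(-1)\), so that \(\N\) has rank \(n\) and determinant \(\omega_C^3\).

We specialize \(C\) to \(E\cup Y\) as follows. Blow up the closed point in the base of the universal deformation of \(E\cup Y\) over \(k\), and localize at the generic point of the exceptional divisor. This gives a discrete valuation ring whose fraction field contains \(K\), and whose residue field \(k'\) is purely transcendental over \(k\). Limits of natural subbundles are defined over \(k'\), and Proposition \ref{prop:torus} remains true over \(k'\). The dualizing sheaf has degree \(n\) on \(E\) and degree \(n+2\) on \(Y\). For \(n\geq8\), the slopes of \(\N|_Y\) lie in \([3,3+\delta_n]\), by Lemma \ref{lem:model} and Proposition \ref{prop:slopes}.

\begin{prop}\label{prop:stable}
If \(g=7\) or \(g\geq9\), then \(\N\) is stable.
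\end{prop}
\begin{proof}
By \cite[Theorem 1.1]{CLV}, the bundle \(\N\) is semistable. Its rank and degree are coprime for \(g=7\) and \(g=9\), so assume \(n\geq8\).

Let \(F\subseteq\N\) be a nonzero natural subbundle of rank \(r\) with \(\mu(F)=\mu(\N)\). By Theorem \ref{thm:franchetta}, \(\det F\simeq\omega_C^\alpha\), where \(\alpha n=3r\). Since the slopes of \(\N|_Y\) are at least \(3\),
\[\deg F_Y\leq3r+6<\alpha(n+2)+n.\]
Lemma \ref{lem:limit} gives \(\deg F_E\geq3r\). Thus \(F_E\) is the sum of some of the \(L_i\), and transitivity gives \(r=n\). Applying this to the sum of all stable subbundles of slope \(\mu(\N)\), we see that \(\N\) is polystable.

Let \(F\) be a nonzero summand of \(\N\). The fibers of \(F^*\subset H^0(\omega_C)\otimes\O\) span a subspace \(W\subseteq H^0(\omega_C)\), and \(W^*\) injects into \(H^0(F)\). The fiber at a general point \(x\) consists of elements of \(W\) vanishing twice at \(x\). Hence \(h^0(F)\geq\rk F+2\). On the other hand, \(h^0(\N)-g\) is the corank of the Wahl map. This corank is \(0\) for \(g=10\) and \(g\geq12\) \cite{CHM}, and is \(1\) for \(g=11\) \cite{CM}. So \(h^0(\N)\leq n+3\), and \(\N\) has only one summand.
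\end{proof}

Call a subalgebra \(\fsl_2\subset\End(\N_x)\) \defi{elementary} if \(\N_x\) is the sum of its standard representation and a trivial representation.

\begin{prop}\label{prop:key}
Let \(n\geq8\), and let \(W\subseteq\End\N\) be a natural subbundle closed under the Lie bracket. Suppose \(W\) has a subbundle \(W'\), not necessarily natural, such that
\begin{enumerate}
\item \(\det W'\) is trivial,
\item the fibers of \(W'\) contain nonzero nilpotent endomorphisms, and
\item \(\delta_n\cdot\rk W'<n\).
\end{enumerate}
Then the geometric generic fiber of \(W\) contains an elementary \(\fsl_2\).
\end{prop}
\begin{proof}
The slopes of \(\End\N|_Y\) are at most \(\delta_n\), so \(\deg W'_Y<n\). Lemma \ref{lem:limit} gives \(\deg W'_E\geq0\). By Proposition \ref{prop:torus},
\[\End\N|_E\simeq\O^{n}\oplus\bigoplus_{i\neq j}\Hom(L_i,L_j),\]
where the line bundles \(\Hom(L_i,L_j)\) have degree zero, and are nontrivial and pairwise nonisomorphic. Hence \(W'_E\) is the sum of a subbundle of the diagonal part \(\O^n\) and some of the \(\Hom(L_i,L_j)\). Condition (2) passes to the limit, because nilpotent lines form a projective variety. So at least one \(\Hom(L_i,L_j)\) occurs.

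Draw an arrow \(i\to j\) when \(i\neq j\) and \(\Hom(L_i,L_j)\subseteq W_E\). We have just found an arrow. Since \(W\) is natural, the Galois group acts on this directed graph, and it is transitive on vertices. So every vertex has an outgoing arrow, and there is a directed cycle. Since \(W_E\) is closed under the bracket, \(i\to j\to l\) with \(l\neq i\) implies \(i\to l\). A shortest cycle therefore has length \(2\). Its two arrows generate an elementary \(\fsl_2\) in the generic fiber of \(W_E\).

Make a base change so that the \(L_i\) are defined, and let \(R\) be the completed local ring of the total space at the generic point of \(E\). The saturated extension of \(W\) is a Lie algebra that is free as an \(R\)-module. By Whitehead's lemma, \(H^2(\fsl_2,-)\) vanishes on finite-dimensional modules. So our copy of \(\fsl_2\) lifts, order by order, to \(R\). The weights of the lifted representation are integers determined by their reductions. Hence the lift is again elementary.
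\end{proof}

\section{Completing the proof in characteristic zero}\label{sec:complete}

We keep the notation of \S\ref{sec:natural}, with \(g=7\) or \(g\geq9\). Thus \(n\geq5\) and \(n\neq6\). Let \(H=\Hol(\N)\), with Lie algebra \(\fh\subseteq\fsl(\N_x)\). The subbundle of \(\End\N\) with fiber \(\fh\) is natural, since holonomy is compatible with automorphisms of \(\bar K\).

\begin{lem}\label{lem:nonzero}
The Lie algebra \(\fh\) is nonzero.
\end{lem}
\begin{proof}
Let \(C_x\subset\pp^{g-2}\) be the projection of \(C\) from a point \(x\in C\). As in \eqref{eq:pointing}, there is an exact sequence
\[0\to\O(2x)\to\N\to N_{C_x}(-1)\to0.\]
By Lemma \ref{lem:infinite}, it suffices to show that \(N_{C_x}^*(2)\otimes\O(3x)\) is generically generated. Green and Lazarsfeld proved that a curve embedded by a complete series \(|L|\), with \(\deg L\geq2g+2-2h^1(L)-\operatorname{Cliff}(C)\) and without trisecant lines, is cut out as a scheme by quadrics \cite[Proposition 2.4.2]{Laz}. This applies to \(L=\omega_C(-x)\), because \(\operatorname{Cliff}(C)\geq3\) and \(C\) has no \(g^1_4\). So \(N_{C_x}^*(2)\) is globally generated.
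\end{proof}

\begin{lem}\label{lem:simple}
The group \(H\) is connected, and \(\fh\) is simple and acts irreducibly on \(\N_x\).
\end{lem}
\begin{proof}
The group \(H\) permutes the isotypic components of \(\N_x\) under \(\fh\). This defines a natural \'etale cover of degree at most \(n\), which is trivial by Lemma \ref{lem:covers}. Since \(H\) is irreducible, there is only one component. The center of \(\fh\) then consists of traceless scalars, so \(\fh\) is semisimple. In the same way, \(H\) preserves each simple ideal of \(\fh\). Hence
\[\N_x=U_1\otimes\dots\otimes U_s\qquad\text{and}\qquad H\subseteq\prod\PGL(U_i),\]
with \(\dim U_i\geq2\). Here there is one factor for each simple ideal, and one for the multiplicity space if its dimension exceeds \(1\).

Suppose \(s\geq2\). Then \(n\) is composite, so \(n\geq8\). Each \(\fsl(U_i)\) is the fiber of a subbundle \(W_i\subset\End\N\) with trivial determinant. The sum \(W=\bigoplus W_i\) is natural, because each \(\End(U_i)\) is either the algebra generated by a simple ideal of \(\fh\) or the commutant of \(\fh\). The smallest \(W_i\) has rank less than \(n\). By Proposition \ref{prop:key}, the algebra \(\bigoplus\fsl(U_i)\) contains an elementary \(\fsl_2\). But in a nontrivial tensor product of two representations of \(\fsl_2\), each of dimension at least \(2\), the highest weight either is at least \(2\) or has multiplicity at least \(2\). This is a contradiction.

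So \(s=1\). By Lemma \ref{lem:nonzero}, \(\fh\) is simple and irreducible. The component group of \(H\) then embeds in the outer automorphism group of \(\fh\), which has order at most \(6\). It defines a natural connected \'etale cover, so it is trivial by Lemma \ref{lem:covers}.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}
Let \(G\subseteq\SL_n\) be the connected group with Lie algebra \(\fh\). Its center is a cyclic group of scalars, of some order \(z\) dividing \(n\). The holonomy reduces the structure group of \(\N\) to \(\mathbb G_m\cdot G\). The character \(\chi(c\cdot h)=c^z\) of this group gives a line bundle \(D\) with
\[D^{n/z}\simeq\det\N\simeq\omega_C^3.\]
A Galois conjugate of the reduction has the same bundle of Lie algebras. It therefore differs from the original by an element of the normalizer of \(G\), which fixes \(\chi\). So \(D\) is natural, and Theorem \ref{thm:franchetta} gives \(n=z\) or \(n=3z\).

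If \(n=z\), then \(z\geq5\). So \(\fh\simeq\fsl_a\) with \(z\mid a\), and \(n\leq a\) forces \(\fh=\fsl_n\).

Suppose \(n=3z\). Then \(z\geq3\), since \(n\geq5\) and \(n\neq6\). Outside type \(A\), we would have either \(z=3\) and type \(E_6\), or \(z=4\) and a faithful representation of \(\operatorname{Spin}_{2m}\) with \(m\geq5\). These require \(n\geq27\) and \(n\geq16\) respectively, which is too large. So \(\fh\simeq\fsl_a\) with \(z\mid a\), and \(n\leq3a\). The representation is not the standard one or its dual, as those have \(n=z\). Up to duality, the remaining nontrivial irreducible representations of dimension at most \(3a\) are \(\Sym^2\) for \(a\leq5\), \(\wedge^2\) for \(4\leq a\leq7\), and the adjoint representation of \(\fsl_3\). Only two of them have \(n=3z\geq9\):
\[\begin{array}{c|ccc}
\N_x&n&\dim\fh&\delta_n\cdot\dim\fh\\\hline
\Sym^2\cc^5&15&24&12\\
\wedge^2\cc^7&21&48&16
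\end{array}\]
In both cases, Proposition \ref{prop:key} applies to the bundle \(W=W'\) with fiber \(\fh\). So \(\fh\) contains an elementary \(\fsl_2\). But a nontrivial action of \(\fsl_2\) on \(\cc^5\) has highest weight at least \(2\) on \(\Sym^2\cc^5\). A nontrivial action on \(\cc^7\) has, on \(\wedge^2\cc^7\), either highest weight at least \(2\) or highest weight \(1\) with multiplicity \(5\). So neither case occurs.

Thus \(H=\PGL_n\) on the generic curve, and Lemma \ref{lem:open} completes the proof. \qed

\subsection*{Proof of Corollary \ref{cor:all}}
Put \(T=T_{\pp^{g-1}}(-1)|_C\), which is stable by \cite{PR}. We show that \(T\) has full holonomy on the generic curve, following the method of Larsen's alternative \cite{Katz}.

Projection from \(x\) gives a subbundle \(\O(x)\subset T\) with quotient \(T_{\pp^{g-2}}(-1)|_{C_x}\). Since \(\Omega_{\pp^{g-2}}(2)\) is globally generated, Lemma \ref{lem:infinite} shows that \(\Hol(T)\) is infinite.

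Write \(M=T^*\) and \(V=H^0(\omega_C)\), so that \(M\) is the kernel of \(V\otimes\O\to\omega_C\). By Noether's theorem, \(H^1(M\otimes\omega_C)=V\) and \(H^1(M\otimes\omega_C^2)=0\). By Petri's theorem, \(V\otimes H^0(M\otimes\omega_C)\to H^0(M\otimes\omega_C^2)\) is surjective. Hence \(H^1(M\otimes M\otimes\omega_C)=V\otimes V\), and dually \(H^0(T\otimes T)=V^*\otimes V^*\).

View points of \(C\) as lines in \(V^*\). The sections of \(T\otimes T\) vanishing at two distinct points \(x\) and \(y\) are spanned by \(x\otimes y\) and \(y\otimes x\). So an endomorphism of \(T\otimes T\) sends \(x\otimes y\) to \(a\,x\otimes y+b\,y\otimes x\), where \(a\) and \(b\) are regular functions on \(C\times C\smallsetminus\Delta\). They are constant, because \(\Delta^2<0\). Thus the endomorphisms of \(T\otimes T\) form a space of dimension \(2\), and so do those of \(T\otimes T^*\). It follows that \(\Hol(T)\) acts irreducibly on \(\fsl_{g-1}\). Its Lie algebra is a nonzero invariant subspace, so \(\Hol(T)=\PGL_{g-1}\).

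By Lemma \ref{lem:open}, both \(N_C\) and \(T\) have full holonomy on a general curve. The Zariski closure of the image of \(\pi_1(C)\) in \(\PGL_{g-2}\times\PGL_{g-1}\) surjects onto both factors, which are nonisomorphic simple groups. By Goursat's lemma it is the whole product. Hence it acts irreducibly on the fiber of \(S_\lambda N_C\otimes S_\mu T\). \qed

\section{Strong semistability in positive characteristic}\label{sec:charp}

We now degenerate to a union of two elliptic curves meeting in \(n=g-1\) points. The characteristic is arbitrary.

\begin{prop}\label{prop:D}
For \(n\geq6\), the bundle \(D_n\) on an elliptic curve \(E\) is semistable.
\end{prop}
\begin{proof}
An elliptic quartic is the intersection of two quadrics. So \(D_4\) is an extension of \(\O(\Gamma)\) by \(\O(\Gamma)^{\oplus2}\), and is semistable of slope \(4\). By Lemmas \ref{lem:collide} and \ref{lem:clusters}, the bundle \(D_n\) specializes to an extension of \(D_4\) by a semistable bundle \(P\) of slope \(3\), whose Jordan--H\"older factors are independent of \(p_1,\dots,p_4\). In particular, the slopes of \(D_n\) are at least \(3\).

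Suppose \(D_n\) is unstable, and let \(Q\) be its last HN factor, of rank \(r\). The determinant of \(Q\) defines a rational map \(E^n\times\mathbb A^n\dashrightarrow\Pic E\). This map is independent of the \(q_i\) and symmetric in the \(p_i\). So it is \(a(p_1)+\dots+a(p_n)\) plus a constant, for an endomorphism \(a\) of \(E\). Translating all the \(p_i\) gives \(na=\deg Q\), so \(a\) is an integer. Since \(0<\deg Q<3n\), we have \(a\in\{1,2\}\).

If \(\mu(Q)=3\), then the limit of \(Q\) is a quotient of \(P\) of slope \(3\). Its determinant is independent of \(p_1\), contradicting \(a\neq0\). Therefore
\[3<\frac{an}{r}<\frac{3n}{n-1},\qquad\text{that is,}\qquad a(n-1)<3r<an.\]
This forces \(a=2\) and \(3r=2n-1\), which proves the proposition unless \(n\equiv2\pmod3\).

In the remaining case \(n\geq8\), and the kernel of \(D_n\to Q\) has degree \(n\) and rank \((n-2)/3\). Its slope is \(3+\frac6{n-2}\). But \(D_n\) specializes to an extension of \(D_{n-2}\) by \(P_{\{1,2\}}\), and we have already shown that \(D_{n-2}\) is semistable. So the slopes of \(D_n\) are at most \(3+\frac3{n-3}\), which is smaller. This is a contradiction.
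\end{proof}

\subsection*{Proof of Theorem \ref{thm:charp}}
Glue two elliptic curves \(E\) and \(E'\) at \(g-1\) general points. By Lemma \ref{lem:model} and Proposition \ref{prop:D}, the restrictions of \(N_{E\cup E'}(-1)\) to both components are semistable. On an elliptic curve, semistable bundles are strongly semistable \cite{MR}. So for every \(e\), the \(e\)th Frobenius pullback is semistable on both components. There it has rank \(g-2\) and degree \(3p^e(g-1)\), so it is stable if \(g-2\) is prime to \(3p\). By \cite[Lemma 4.1 and Proposition 2.3]{CLV22}, a bundle on a smoothing that is (semi)stable on both components of the special fiber is (semi)stable on the geometric generic fiber. \qed

\end{document}
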